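\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\AHT}{\mathrm{Area}_{\mathrm{HT}}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Uniformization and minimal entropy for metric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every length metric on a closed surface $M$ of negative Euler characteristic satisfies $h^2\,\Ha^2(M)\geq 2\pi|\chi(M)|$, where $h$ is the volume entropy and $\Ha^2$ is Hausdorff measure. This extends Katok's inequality, with its sharp constant, from Riemannian metrics to arbitrary metrics. It solves the minimal entropy problem for reversible Finsler surfaces with the Busemann area, for which we also show that only metrics of constant curvature attain equality. For the Holmes--Thompson area the inequality is false on every such surface. As a corollary, hyperbolic structures are the unique minimizers of Hilbert area among convex projective structures. The proof combines the Ntalampekos--Romney uniformization of metric surfaces with a calibration whose estimate is the isoperimetric inequality in a normed plane.
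\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \textit{closed metric surface} we mean a metric space $M$ whose underlying topological space is a compact connected $2$-manifold without boundary. Its area is the Hausdorff $2$-measure $\Ha^2(M)$, normalized to agree with Lebesgue measure in the plane. A length metric on $M$ lifts to the universal cover, and the exponential growth rate of balls there is the \textit{volume entropy} $h(M)$. Katok \cite{Kat} proved that if $\chi(M)<0$ and the metric is Riemannian, then
\begin{equation}\label{eq:katok}
 h(M)^2\,\Ha^2(M)\geq 2\pi|\chi(M)|,
\end{equation}
with equality only for constant curvature. Besson--Courtois--Gallot \cite{BCG} established the corresponding statement in higher dimensions.

The \textit{minimal entropy problem for Finsler metrics} asks whether hyperbolic metrics remain optimal when the tangent spaces carry arbitrary norms; see \cite{Ver,BN,AASS}. It depends on the choice of area, the two standard choices being those of Busemann and of Holmes--Thompson. To our knowledge, it has been open on surfaces for both. The purpose of this paper is to settle it for both, and to prove \eqref{eq:katok} without any regularity assumption on the metric.

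\subsection{The entropy inequality}

Our main result does not require a length metric. Let $X$ be a metric space homeomorphic to the plane. Let $\Gamma$ be a group of isometries of $X$ acting freely and properly discontinuously, such that $M=X/\Gamma$ is a closed surface. We give $M$ the quotient metric, which is locally isometric to that of $X$. For a base point $o\in X$, the \textit{critical exponent} is
\[
 \delta(\Gamma)=\inf\Big\{s>0:\ \sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}<\infty\Big\}.
\]
If $X$ is the universal cover of a closed length surface $M$, then $\delta(\Gamma)=h(M)$.

\begin{thm}\label{thm:main}
Let $X$, $\Gamma$ and $M$ be as above, with $\chi(M)<0$. Then
\begin{equation}\label{eq:main}
 \delta(\Gamma)^2\,\Ha^2(M)\geq 2\pi|\chi(M)|.
\end{equation}
In particular, \eqref{eq:katok} holds for every length metric on $M$.
\end{thm}

The hyperbolic plane attains equality. We show that it is the only extremal space in two classes. The first is defined by property (ET) of Lytchak--Wenger \cite{LW}, which says that the space is infinitesimally Euclidean; see Section \ref{sec:unif}. It includes continuous Riemannian metrics and metrics with a one-sided curvature bound in the sense of Alexandrov.

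\begin{thm}\label{thm:rigidity}
Suppose that equality holds in \eqref{eq:main} and that one of the following is true.
\begin{enumerate}[label=\normalfont(\arabic*)]
 \item\label{it:ET} $X$ has property {\normalfont(ET)}.
 \item\label{it:Finsler} $X$ is the universal cover of a smooth reversible Finsler surface $M$.
\end{enumerate}
Then $(X,\delta(\Gamma)\,d)$ is isometric to the hyperbolic plane.
\end{thm}

No assumption on curvature or conjugate points is made in \ref{it:Finsler}. We have not been able to determine the equality case in general.

\begin{ques}
Is there a length metric, not of constant curvature, for which \eqref{eq:katok} is an equality?
\end{ques}

\subsection{Finsler surfaces}

The Busemann area of a reversible Finsler metric is its Hausdorff measure \cite{Bus}. Thus Theorems \ref{thm:main} and \ref{thm:rigidity} give a positive solution of the minimal entropy problem for this area, together with uniqueness. The same then holds for the topological entropy of the geodesic flow, which is at least $h(M)$; see \cite{AASS}. For the Holmes--Thompson area the answer is the opposite.

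\begin{thm}\label{thm:HT}
Every closed surface $M$ with $\chi(M)<0$ carries a smooth reversible Finsler metric with
\[
 h(M)^2\,\AHT(M)<5.9\,|\chi(M)|<2\pi|\chi(M)|.
\]
\end{thm}

In the other direction, Mahler's inequality for planar symmetric convex bodies gives $\AHT\geq(8/\pi^2)\Ha^2$. Hence Theorem \ref{thm:main} yields $h(M)^2\AHT(M)\geq(16/\pi)|\chi(M)|$, where $16/\pi>5.09$. We do not know the optimal constant.

\subsection{Convex projective surfaces}

A closed convex projective surface is a compact quotient $M$ of a properly convex domain in $\R\mathbb P^2$ by a discrete group of projective maps acting freely. It carries the Hilbert metric, normalized so that an ellipse has curvature $-1$. This is a Finsler metric, which in general is not smooth. If $\chi(M)<0$, the domain is strictly convex, and Crampon \cite{Cra} proved that $h(M)\leq1$, with equality only if the domain is an ellipse. Combining this with Theorem \ref{thm:main}, we obtain the following.

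\begin{cor}\label{cor:hilbert}
If $M$ is a closed convex projective surface with $\chi(M)<0$, then
\[
 \Ha^2(M)\geq \frac{2\pi|\chi(M)|}{h(M)^2}\geq 2\pi|\chi(M)|.
\]
The area equals $2\pi|\chi(M)|$ if and only if the structure is hyperbolic.
\end{cor}

A lower bound with a smaller constant follows from the estimate of Colbois--Vernicos--Verovic \cite{CVV} for ideal triangles. Non-sharp bounds relating Hilbert volume and entropy in higher dimensions are proved in \cite{ABC}.

\subsection{Previous results and method of proof}

Verovic \cite{Ver} showed that hyperbolic metrics are critical points in the Finsler problem, and that the analogous minimality fails for locally symmetric spaces of higher rank. Boland--Newberger \cite{BN} adapted the method of \cite{BCG} to Finsler manifolds, at the cost of a factor measuring the eccentricity of the norms. Abbondandolo--Alves--Sa\u{g}lam--Schlenk \cite{AASS} obtained lower bounds that lose a dimensional constant. Systolic inequalities for general metric surfaces were recently proved by Ikonen--Marti--Vikman \cite{IMV}.

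Our starting point is the work of Ntalampekos--Romney \cite{NR2}. They approximate a metric surface of finite area by polyhedral surfaces with controlled area, uniformize these, and pass to a limit. The outcome is a Sobolev parametrization of $M$ by a hyperbolic surface. For length surfaces, see also \cite{NR1,MW}. Applying Katok's theorem to the polyhedral surfaces cannot give the sharp constant, since their areas may have to exceed that of $M$ by the factor $4/\pi$ \cite[Example 8.2]{NR2}. We therefore work with the limiting parametrization, and we use the whole norm given by its metric derivative, rather than the John ellipse of that norm.

Through the parametrization, the Patterson--Sullivan measures of $X$ become a Sobolev family of measures on the circle at infinity of the hyperbolic surface. The derivative of this family at a point traces out a closed curve in the cotangent plane. The signed area of the curve defines a $2$-form, whose integral is $|\chi(M)|/2$ by Stokes' theorem. The isoperimetric inequality in a normed plane bounds this form by exactly the right multiple of Hausdorff measure. For a Finsler metric the identity map can serve as the parametrization; uniformization is what makes the argument available for all metrics.

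The use of an invariant $2$-form on boundary measures to prove Katok's inequality comes from the calibration argument in \cite{BCG}. Forms given by signed areas appear in Ivanov's work on minimal fillings \cite{Iva}. The sharp estimate in Lemma \ref{lemm:key} is a relative of the inequality by which Burago--Ivanov \cite{BI} calibrate planes for the Busemann area. Uniformization was used to obtain Stokes' theorem on metric surfaces by Basso--Marti--Wenger \cite{BMW}.

\subsection{Outline}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:calibration} we define the calibration and prove the pointwise estimate. Theorem \ref{thm:main} is proved in Section \ref{sec:inequality} and Theorem \ref{thm:rigidity} in Section \ref{sec:equality}. Section \ref{sec:example} gives the example for Theorem \ref{thm:HT} and does not depend on Sections \ref{sec:calibration}--\ref{sec:equality}.

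\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and area}

We write $|E|$ for the Lebesgue measure of $E\subset\R^2$, and we identify $\R^2$ with its dual. For a seminorm $N$ on $\R^2$, let
\[
 B_N=\{v: N(v)\leq1\},\qquad B_N^*=\{\xi:\langle\xi,v\rangle\leq N(v)\text{ for all }v\},
\]
and let $J(N)=\pi/|B_N|$. Thus $J(N)=0$ if $N$ is degenerate. In local coordinates, the Busemann area of a Finsler metric $F$ has density $J(F_x)$, and the Holmes--Thompson area has density $|B^*_{F_x}|/\pi$.

We call a norm $N$ \textit{smooth} if, away from the origin, $N^2$ is smooth and has positive definite Hessian. Then $B_N$ and $B_N^*$ are strictly convex, and $v\mapsto dN_v$ is a diffeomorphism from $\partial B_N$ onto $\partial B_N^*$. The \textit{cone measure} of $N$ is the probability measure on $\partial B_N$ given by
\[
 \nu_N(A)=\frac{|\{tv: v\in A,\ 0\leq t\leq 1\}|}{|B_N|}.
\]
A smooth reversible Finsler metric is a field of smooth norms that is smooth on the complement of the zero section of the tangent bundle.

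\subsection{Uniformization of metric surfaces}\label{sec:unif}

Let $u$ be a map of class $W^{1,2}$ from a Riemannian surface into a metric space. At almost every point $z$ it has an approximate metric derivative $N_z$, which is a seminorm on the tangent plane. The maximal stretch $\max_{|v|=1}N_z(v)$ is square integrable. If $\beta$ is a $1$-Lipschitz function on the target, then $\beta\circ u\in W^{1,2}_{\loc}$ and
\begin{equation}\label{eq:chain}
 d(\beta\circ u)_z\in B^*_{N_z}\quad\text{for a.e. }z.
\end{equation}
See \cite[Sect.\ 4]{LW} for these facts. The target has \textit{property (ET)} if, for every such map from a disk, $N_z$ is almost everywhere either degenerate or induced by an inner product.

\begin{thm}[Ntalampekos--Romney]\label{thm:NR}
Let $M$ be a closed metric surface with $\Ha^2(M)<\infty$ and $\chi(M)<0$. There exist a closed hyperbolic surface $Z$ and a map $u\colon Z\to M$ of class $W^{1,2}$ with the following properties.
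\begin{enumerate}[label=\normalfont(\roman*)]
 \item The map $u$ is a uniform limit of homeomorphisms.
 \item For a.e.\ $z\in Z$, the seminorm $N_z$ is either a norm or zero.
 \item We have $\int_Z J(N_z)\,dz\leq\Ha^2(M)$.
\end{enumerate}
\end{thm}

Here $u$ is the weakly quasiconformal map of \cite[Thm.\ 1.3]{NR2}, and (i) follows from \cite[Thm.\ 6.3]{NR2}. Properties (ii) and (iii) are established in the proof of \cite[Thm.\ 6.1]{NR2}, where $J(N_z)$ is identified with the Radon--Nikodym derivative of the measure $E\mapsto\Ha^2(u(E))$. See also \cite[Sect.\ 2]{MN}.

We will also use the following rigidity theorem \cite[Thm.\ 1.1]{MN}.

\begin{thm}[Meier--Ntalampekos]\label{thm:MN}
A $1$-Lipschitz map from a closed metric surface onto a closed Riemannian surface of the same area is an isometry.
\end{thm}

\subsection{Wulff's inequality}

Let $K\subset\R^2$ be a convex body with the origin in its interior, and let $h_K(\xi)=\max_{v\in K}\langle\xi,v\rangle$. For a set $E$ of finite perimeter with outer normal $n_E$, put
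\[
 \Per_K(E)=\int_{\partial^*E}h_K(n_E)\,d\Ha^1.
\]
If $|E|<\infty$, then
\begin{equation}\label{eq:wulff}
 4|K|\,|E|\leq \Per_K(E)^2.
\end{equation}
When $|E|>0$, equality holds only if $E$ agrees, up to a null set, with a translate of $sK$ for some $s>0$ \cite{FM}. Note that $\Per_K(sK)=2s|K|$.

\section{A calibration on the space of measures}\label{sec:calibration}

We identify the circle $\Sp$ with $[0,2\pi)$. For finite signed measures $q,r$ on $\Sp$, each of total mass zero, define
\begin{equation}\label{eq:B}
 \B(q,r)=\frac12\iint\sgn(\theta'-\theta)\,dq(\theta)\,dr(\theta'),
\end{equation}
where $\sgn(0)=0$. This form is bilinear and skew-symmetric.

\begin{lemm}\label{lemm:invariance}
If $\gamma$ is an orientation-preserving homeomorphism of $\Sp$, then $\B(\gamma_*q,\gamma_*r)=\B(q,r)$.
\end{lemm}

\begin{proof}
The function
\[
 c(a,\theta,\theta')=\sgn(\theta-a)+\sgn(\theta'-\theta)+\sgn(a-\theta')
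\]
equals $1$ on positively oriented triples, $-1$ on negatively oriented triples, and $0$ when two entries coincide. Hence it is invariant under $\gamma$. Since $q$ and $r$ have total mass zero, we have $2\B(q,r)=\iint c(a,\theta,\theta')\,dq(\theta)\,dr(\theta')$ for every $a\in\Sp$.
\end{proof}

The next lemma is the source of the sharp constant. We denote by $R$ the clockwise rotation of $\R^2$ by a right angle.

\begin{lemm}\label{lemm:key}
Let $N$ be a seminorm on $\R^2$, let $(\Xi,\PP)$ be a probability space, and let $\theta\colon\Xi\to\Sp$ and $\xi\colon\Xi\to B_N^*$ be measurable. Set
\[
 m=\int\xi\,d\PP,\qquad p=\theta_*\PP,\qquad q=(q_1,q_2)=\theta_*\big((\xi-m)\PP\big).
\]
Then
\begin{equation}\label{eq:key}
 \B(q_1,q_2)\leq\frac{J(N)}{4\pi}.
\end{equation}
If $N$ is a smooth norm and equality holds, then the following are true.
\begin{enumerate}[label=\normalfont(\roman*)]
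 \item\label{it:mean} We have $m=0$.
 \item\label{it:law} The distribution of $\xi$ is the image of $\nu_N$ under $v\mapsto dN_v$.
 \item\label{it:curve} The measure $p$ has no atoms, and $q([0,t))=P\big(p([0,t))\big)$ for all $t\in[0,2\pi)$. Here $P\colon[0,1]\to\R^2$ runs once counterclockwise around a translate of $(2|B_N|)^{-1}R(\partial B_N)$, with $h_{B_N}(P')=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
\textit{Step 1: Reduction to a closed curve.}
Let $\bar\xi\colon\Sp\to B_N^*$ be the conditional mean of $\xi$ given $\theta$, so that $q=(\bar\xi-m)p$. Choose a non-decreasing map $\vartheta\colon(0,1)\to[0,2\pi)$ that pushes Lebesgue measure forward to $p$, and define
\[
 w=\bar\xi\circ\vartheta-m,\qquad P(t)=\int_0^tw.
\]
Then $P$ is a closed Lipschitz curve, and $q([0,t))=P(p([0,t)))$. Since $w(t)\wedge w(t')=0$ whenever $\vartheta(t)=\vartheta(t')$, we have
\[
 \B(q_1,q_2)=\frac14\iint\sgn(t'-t)\,w(t)\wedge w(t')\,dt\,dt'=\frac12\int_0^1P\wedge P'.
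\]
In other words, $\B(q_1,q_2)$ is the signed area enclosed by $P$.

If $N$ is degenerate, then $B_N^*$ is contained in a line. If $N$ is a norm and $m\in\partial B_N^*$, then $\xi$ lies almost surely on a line supporting $B_N^*$ at $m$. In both cases $P$ is contained in a line and the signed area vanishes. We may therefore assume that $N$ is a norm and that $m$ is an interior point of $B_N^*$.

\smallskip
\textit{Step 2: The effect of the mean.}
Consider the convex body
\[
 K=\{v: N(v)-\langle m,v\rangle\leq1\}.
\]
For $\eta\in B_N^*$ and $v\in K$ we have $\langle\eta-m,v\rangle\leq1$. Hence $h_K(w)\leq1$ almost everywhere. In polar coordinates,
\[
 |K|=\frac12\int_{|e|=1}\big(N(e)-\langle m,e\rangle\big)^{-2}\,d\Ha^1(e).
\]
Pair each $e$ with $-e$. Since $N(-e)=N(e)$ and $t\mapsto t^{-2}$ is strictly convex, we obtain
\begin{equation}\label{eq:santalo}
 |K|\geq|B_N|,\quad\text{with equality only if }m=0.
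\end{equation}

\smallskip
\textit{Step 3: The isoperimetric estimate.}
Let $\omega$ be the winding number of $P$. It is an integer-valued function of bounded variation with compact support. By Green's theorem, $\int\omega$ is the signed area and $-D\omega=P_*(Rw\,dt)$. Put $E_k=\{\omega\geq k\}$. The coarea formula and the convexity of $h_{RK}$ give
\begin{equation}\label{eq:perimeter}
 \sum_{k\in\Z}\Per_{RK}(E_k)=\int h_{RK}(-D\omega)\leq\int_0^1h_K(w)\,dt\leq1.
\end{equation}
Using \eqref{eq:wulff} and \eqref{eq:santalo}, we conclude that
\[
 \int\omega\leq\sum_{k\geq1}|E_k|\leq\frac{1}{4|K|}\sum_{k\geq1}\Per_{RK}(E_k)^2\leq\frac1{4|K|}\leq\frac1{4|B_N|}=\frac{J(N)}{4\pi}.
\]

\smallskip
\textit{Step 4: The equality case.}
Suppose that $N$ is a smooth norm and that equality holds. Write $B=B_N$. By \eqref{eq:santalo} we have $m=0$ and $K=B$. Moreover, $\Per_{RB}(E_1)=1$ and all other terms of the sum in \eqref{eq:perimeter} vanish. Thus $\omega$ is the indicator function of a translate $E$ of $(2|B|)^{-1}RB$, and $-D\omega=n_E\,\Ha^1|_{\partial E}$.

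Let $\bar w$ be the conditional mean of $w$ given the value of $P$. Then $-D\omega=R\bar w\,P_*(dt)$. Equality in \eqref{eq:perimeter} means that $h_B(\bar w)=1$ almost everywhere. Since $B_N^*=\{h_B\leq1\}$ is strictly convex, it follows that $w=\bar w\circ P$ almost everywhere. Therefore
\[
 P_*(dt)=h_{RB}(n_E)\,\Ha^1|_{\partial E},\qquad Rw=\frac{n_E}{h_{RB}(n_E)}\circ P.
\]
So $P$ lies in $\partial E$ and follows the positively oriented tangent field, normalized by $h_B(P')=1$. It goes around once because $\Per_{RB}(E)=1$. An atom of $p$ would produce a segment in $\partial E$, which is impossible. This proves \ref{it:mean} and \ref{it:curve}.

Finally, write $P(t)=\text{const}+(2|B|)^{-1}Rv(t)$ with $v(t)\in\partial B$. The two displayed identities say that $v(t)$ has distribution $\nu_N$ and that $w(t)=dN_{v(t)}$. In particular, $\bar\xi$ takes values in $\partial B_N^*$ almost surely. By strict convexity again, $\xi=\bar\xi\circ\theta$ almost surely, and \ref{it:law} follows.
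\end{proof}

\section{The entropy inequality}\label{sec:inequality}

Let $X$, $\Gamma$ and $M$ be as in Theorem \ref{thm:main}. The area of $M$ is positive, since $M$ has topological dimension $2$. The critical exponent is positive, since $\Gamma$ has exponential growth and $d(o,\gamma o)$ is at most a constant times the word length of $\gamma$. We may therefore assume that both are finite, and we rescale the metric so that $\delta(\Gamma)=1$. Passing to a subgroup of index two preserves the critical exponent and doubles both the area and the Euler characteristic. Hence we may also assume that $M$ is orientable.

Let $u\colon Z\to M$ be given by Theorem \ref{thm:NR}. As a uniform limit of homeomorphisms, it is surjective and induces an isomorphism of fundamental groups. Thus we can write $Z=\D/\Gamma$, where $\Gamma$ acts on the unit disk $\D$ by M\"obius transformations. The map $u$ lifts to an equivariant surjection $\tilde u\colon\D\to X$ of class $W^{1,2}_{\loc}$. We continue to write $N_z$ for its metric derivative. In particular, $\Gamma$ now acts on $\Sp=\partial\D$ by orientation-preserving homeomorphisms.

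\subsection{Measures on the circle}

We use a version of the construction of Patterson and Sullivan \cite{Pat,Sul}. Let $\mathcal L$ be the space of $1$-Lipschitz functions on $X$ that vanish at $o$. With the topology of pointwise convergence, it is compact and metrizable. It contains the functions
\[
 \beta_\gamma=d(\cdot,\gamma o)-d(o,\gamma o),\qquad\gamma\in\Gamma.
\]
A \textit{horofunction} is a limit of functions $\beta_{\gamma_n}$ with $d(o,\gamma_no)\to\infty$. We set $\Xi=\mathcal L\times\Sp$ and denote the two coordinates by $\beta$ and $\theta$.

\begin{lemm}\label{lemm:PS}
There is a Borel probability measure $\lambda$ on $\Xi$ such that the measures
\[
 \mu_x=\theta_*\big(e^{-\beta(x)}\lambda\big),\qquad x\in X,
\]
satisfy $\gamma_*\mu_x=\mu_{\gamma x}$ for all $\gamma\in\Gamma$. If $X$ is a length space, then $\beta$ is a horofunction $\lambda$-almost surely.
\end{lemm}

\begin{proof}
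Fix a probability measure $\tau$ on $\Sp$. For $s>1$, let $S(s)=\sum_\gamma e^{-s\,d(o,\gamma o)}$ and
\[
 \lambda^s=\frac1{S(s)}\sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}\,\delta_{\beta_\gamma}\otimes\gamma_*\tau,
\]
where $\delta_{\beta_\gamma}$ is a Dirac mass. The measures
\[
 \theta_*\big(e^{-s\beta(x)}\lambda^s\big)=\frac1{S(s)}\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma o)}\,\gamma_*\tau
\]
depend equivariantly on $x$. Any weak limit $\lambda$ of $\lambda^s$ along a sequence $s\downarrow1$ has the first property.

Now suppose that $X$ is a length space. Let $D$ be the diameter of $M$, and let $k(r)$ be the number of $\gamma\in\Gamma$ with $d(o,\gamma o)\leq r+2D$. Cutting a geodesic from $o$ to $\gamma o$ into two pieces shows that $k(r+r')\leq k(r)k(r')$. Since $k$ has exponential growth rate $1$, this implies $k(r)\geq e^r$. Hence $S(s)\to\infty$ as $s\downarrow1$. It follows that, for each $r$, the function $\beta$ lies $\lambda$-almost surely in the closure of $\{\beta_\gamma: d(o,\gamma o)\geq r\}$.
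\end{proof}

We note that
\begin{equation}\label{eq:harnack}
 \mu_x\leq e^{d(x,y)}\mu_y\quad\text{for all }x,y\in X.
\end{equation}

\subsection{The pulled-back form}

Put $n(x)=\mu_x(\Sp)$. For $z\in\D$ and $a=(\beta,\theta)\in\Xi$, define
\[
 f(z,a)=\frac{e^{-\beta(\tilde u(z))}}{n(\tilde u(z))},\qquad \PP_z=f(z,\cdot)\lambda,\qquad p_z=\theta_*\PP_z.
\]
Thus $p_z$ is the probability measure proportional to $\mu_{\tilde u(z)}$, and $p_{\gamma z}=\gamma_*p_z$. Let
\[
 \xi(z,a)=-d(\beta\circ\tilde u)_z,\qquad m(z)=\int_\Xi\xi(z,\cdot)\,d\PP_z.
\]
We take a jointly measurable version of $\xi$, obtained from difference quotients. By \eqref{eq:chain} and Fubini's theorem, for a.e.\ $z$ we have $\xi(z,a)\in B^*_{N_z}$ for $\lambda$-a.e.\ $a$. Differentiating under the integral sign gives
\begin{equation}\label{eq:derivatives}
 d\log(n\circ\tilde u)=m,\qquad d_zf=(\xi-m)f.
\end{equation}
For $z$ in a compact set, $f$ is bounded and $|d_zf|$ is dominated by an $L^2$ function of $z$, uniformly in $a$.

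Define the covector-valued measure
\[
 dp_z=(\partial_1p_z,\partial_2p_z)=\theta_*\big((\xi(z,\cdot)-m(z))\PP_z\big).
\]
It has total mass zero. For each Borel set $A\subset\Sp$, the covector $dp_z(A)$ is the weak differential of $z\mapsto p_z(A)$. Applying this to a countable family of arcs, we see that $dp$ is $\Gamma$-equivariant almost everywhere. By Lemma \ref{lemm:invariance}, the locally integrable $2$-form
\[
 \Omega=\B(\partial_1p,\partial_2p)\,dx_1\wedge dx_2
\]
is $\Gamma$-invariant, so it descends to $Z$.

\begin{prop}\label{prop:stokes}
We have $\int_Z\Omega=|\chi(M)|/2$.
\end{prop}

\begin{proof}
Let $p_z^0$ be the harmonic measure of $\D$ at $z$, and define $\Omega^0$ from $p^0$ in the same way. At $z=0$ we have
\[
 \partial_1p^0=\frac{\cos\theta}{\pi}\,d\theta,\qquad\partial_2p^0=\frac{\sin\theta}{\pi}\,d\theta.
\]
The associated closed curve is a positively oriented circle of radius $1/\pi$. So $\Omega^0=\pi^{-1}dx_1\wedge dx_2$ at the origin, where the hyperbolic area form is $4\,dx_1\wedge dx_2$. By M\"obius invariance, $\Omega^0$ is everywhere $1/(4\pi)$ times the hyperbolic area form. The Gauss--Bonnet theorem gives $\int_Z\Omega^0=|\chi(M)|/2$.

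Now let $q=p-p^0$ and $r=p+p^0$. The measures $q_z$ and $dr_z$ have total mass zero, so
\[
 \alpha=\tfrac12\,\B(q,dr)
\]
is a $1$-form with coefficients in $L^2_{\loc}(\D)$. It is $\Gamma$-invariant by Lemma \ref{lemm:invariance}. We claim that, in the sense of distributions,
\begin{equation}\label{eq:exact}
 d\alpha=\tfrac12\big(\B(\partial_1q,\partial_2r)-\B(\partial_2q,\partial_1r)\big)\,dx_1\wedge dx_2=\Omega-\Omega^0.
\end{equation}
The second equality is a consequence of bilinearity and skew-symmetry.

For the first, consider the disjoint union $\Xi\sqcup\Sp$ with the measure $\sigma$ that equals $\lambda$ on $\Xi$ and $d\theta/2\pi$ on $\Sp$. Extend $\theta$ by the identity and $f$ by zero to $\Sp$. Let $f^0(z,\cdot)$ be the Poisson kernel on $\Sp$ and zero on $\Xi$. Then
\[
 \alpha=\frac14\iint\sgn\big(\theta(a')-\theta(a)\big)\,(f-f^0)(\cdot,a)\ d_z(f+f^0)(\cdot,a')\ d\sigma(a)\,d\sigma(a').
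\]
For $\varphi,\psi\in W^{1,2}_{\loc}$ we have $d(\varphi\,d\psi)=d\varphi\wedge d\psi$ in the sense of distributions. We apply this for each pair $(a,a')$ and integrate. The bounds following \eqref{eq:derivatives} justify the use of Fubini's theorem, and \eqref{eq:exact} follows.

The form $\alpha$ descends to the closed surface $Z$. Testing \eqref{eq:exact} there against the constant function $1$ gives $\int_Z\Omega=\int_Z\Omega^0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For a.e.\ $z$, we apply Lemma \ref{lemm:key} to the seminorm $N_z$, the probability measure $\PP_z$ and the map $\xi(z,\cdot)$. This gives
\begin{equation}\label{eq:pointwise}
 \B(\partial_1p_z,\partial_2p_z)\leq\frac{J(N_z)}{4\pi}.
\end{equation}
By Proposition \ref{prop:stokes} and Theorem \ref{thm:NR}(iii),
\begin{equation}\label{eq:final}
 \frac{|\chi(M)|}{2}=\int_Z\Omega\leq\frac1{4\pi}\int_ZJ(N_z)\,dz\leq\frac{\Ha^2(M)}{4\pi}.
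\end{equation}
Since $\delta(\Gamma)=1$, this is \eqref{eq:main}. \qed

\section{The equality case}\label{sec:equality}

We keep the normalizations and notation of Section \ref{sec:inequality}, and we assume that $\Ha^2(M)=2\pi|\chi(M)|$. By \eqref{eq:final}, equality holds in \eqref{eq:pointwise} for a.e.\ $z$.

In case \ref{it:Finsler} of Theorem \ref{thm:rigidity}, we let $Z$ be $M$ with any hyperbolic metric and we let $u$ be the identity. This map has all the properties listed in Theorem \ref{thm:NR}, with $N_z=F_z$, where $F$ is the Finsler metric.

In both cases, for a.e.\ $z$ the seminorm $N_z$ is either a smooth norm or zero. If it is zero, then $m(z)=0$ and $dp_z=0$. Otherwise $m(z)=0$ by Lemma \ref{lemm:key}\ref{it:mean}. By \eqref{eq:derivatives} and the surjectivity of $\tilde u$, the function $n$ is constant, and so it equals $n(o)=1$. Thus all the measures $\mu_x$ are probability measures.

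\subsection{Infinitesimally Euclidean surfaces}

\begin{proof}[Proof of Theorem \ref{thm:rigidity} in case \ref{it:ET}]
By \eqref{eq:final}, $N_z$ is a norm on a set of positive measure. So Lemma \ref{lemm:key}\ref{it:curve} and \eqref{eq:harnack} show that the measures $\mu_x$ have no atoms. Their common support is a non-empty closed $\Gamma$-invariant set, so it is all of $\Sp$. Hence
\[
 \zeta_x(t)=\exp\big(2\pi i\,\mu_x([0,t))\big)
\]
defines an orientation-preserving homeomorphism of the circle that takes $\mu_x$ to normalized Lebesgue measure.

When $N_z$ comes from an inner product, the curve in Lemma \ref{lemm:key}\ref{it:curve} has the form
\[
 P_z(s)=a_z+b_ze^{2\pi is}+\bar b_ze^{-2\pi is}
\]
for a real covector $a_z$ and a complex covector $b_z$. When $N_z=0$ we set $a_z=b_z=0$. For each fixed $t$, the function $\zeta(z)=\zeta_{\tilde u(z)}(t)$ is continuous, lies in $W^{1,2}_{\loc}(\D)$, and satisfies
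\[
 d\zeta=2\pi i\,\big(b_z\zeta^2+a_z\zeta+\bar b_z\big)
\]
almost everywhere. This is a Riccati equation whose coefficients do not depend on $t$. By the chain rule, the cross-ratio of the four solutions given by four distinct values of $t$ has zero differential, so it is constant. Therefore, for each $x\in X$, the map $\zeta_x\circ\zeta_o^{-1}$ is the boundary map of a conformal automorphism of $\D$.

It follows that $(\zeta_o)_*\mu_x$ is the harmonic measure $p^0_{\Phi(x)}$ of a unique point $\Phi(x)\in\D$. The maximum of the density $dp^0_z/dp^0_{z'}$ is the exponential of the hyperbolic distance between $z$ and $z'$. So $\Phi\colon X\to\D$ is $1$-Lipschitz for the hyperbolic metric, by \eqref{eq:harnack}.

For $\gamma\in\Gamma$, the map $\zeta_{\gamma o}\circ\gamma\circ\zeta_o^{-1}$ preserves Lebesgue measure and orientation, so it is a rotation. Hence $\gamma'=\zeta_o\circ\gamma\circ\zeta_o^{-1}$ is a M\"obius transformation, and $\Phi(\gamma x)=\gamma'\Phi(x)$. The group $\Gamma'$ of these transformations is conjugate on the circle to the deck group of $Z$. Thus it is torsion-free and acts properly discontinuously and cocompactly on triples of distinct points. Consequently $Z'=\D/\Gamma'$ is a closed hyperbolic surface, of area $2\pi|\chi(M)|=\Ha^2(M)$.

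The map $\Phi$ descends to a $1$-Lipschitz map $M\to Z'$. This map induces an isomorphism of fundamental groups, so it has degree $\pm1$ and is surjective. By Theorem \ref{thm:MN} it is an isometry. Hence $\Phi$ is a homeomorphism and a local isometry. Subdividing hyperbolic segments shows that $\Phi^{-1}$ is $1$-Lipschitz as well, so $\Phi$ is an isometry.
\end{proof}

\subsection{Finsler surfaces}

We first recall some standard facts; see \cite{BCS}. Let $SX$ be the unit tangent bundle, $\phi_t$ the geodesic flow, and $c_v$ the geodesic with initial velocity $v\in SX$. Let $e(v)$ be the positively oriented unit normal to $v$ for the fundamental tensor $g_v$. The component $Y(t)$ in the direction $e(\phi_tv)$ of a Jacobi field along $c_v$ satisfies
\begin{equation}\label{eq:jacobi}
 Y''(t)+K(\phi_tv)Y(t)=0,
\end{equation}
where $K\colon SX\to\R$ is the flag curvature. The flow preserves the Liouville measure $\ell$. Since $F$ is reversible, $g_v$, $K$ and $\ell$ are invariant under $v\mapsto-v$. Finally, a theorem of Akbar-Zadeh \cite{AZ} states that a closed Finsler manifold of constant negative flag curvature is Riemannian. It therefore suffices to show that $K=-1$.

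\begin{proof}[Proof of Theorem \ref{thm:rigidity} in case \ref{it:Finsler}]
Let $\nu_x$ denote the cone measure of $F_x$. By Lemma \ref{lemm:PS}, $\beta$ is almost surely a horofunction. By Lemma \ref{lemm:key}\ref{it:law}, for a.e.\ $x\in X$ the following holds. For $\lambda$-almost every point of $\Xi$, the function $\beta$ is differentiable at $x$, there is a unique unit vector $V(x,\beta)$ with $d\beta_x(V(x,\beta))=-1$, and
\begin{equation}\label{eq:law}
 V(x,\cdot)_*\big(e^{-\beta(x)}\lambda\big)=\nu_x.
\end{equation}

\smallskip
\textit{Step 1: All geodesics are minimizing.}
Let $\beta=\lim\beta_{\gamma_n}$ be a horofunction and let $x\in X$. Minimizing segments from $x$ to $\gamma_no$ subconverge to a minimizing ray $c_v$ along which $\beta$ decreases at unit rate. If $\beta$ is differentiable at $x$, then $v=V(x,\beta)$. By \eqref{eq:law}, the vectors that generate minimizing rays are dense in $SX$. They also form a closed set. Hence every geodesic of $X$ is minimizing, and the distance function is smooth off the diagonal.

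\smallskip
\textit{Step 2: Regularity of horofunctions.}
By Step 1, the segments above remain minimizing when extended backward beyond $x$. So for every horofunction $\beta$ and every $x$ there is a unit vector $v$ at $x$ such that
\[
 \beta(c_v(t))=\beta(x)-t\quad\text{for all }t\in\R.
\]
Since $\beta$ is $1$-Lipschitz, for all $y\in X$ we have
\[
 \beta(x)+1-d(y,c_v(-1))\leq\beta(y)\leq\beta(x)-1+d(y,c_v(1)),
\]
with equality at $y=x$. The two bounds are smooth near $x$. Their second derivatives are bounded locally uniformly in $x$ and independently of $\beta$. Thus $\beta$ is differentiable everywhere, and $d\beta$ is locally Lipschitz, uniformly in $\beta$. Moreover $v=V(x,\beta)$, and $V$ is continuous in both variables by the uniqueness of $v$. It follows that
\[
 \Psi^\beta_t(x)=c_{V(x,\beta)}(t)
\]
is a flow of locally bi-Lipschitz homeomorphisms of $X$, with
\[
 V(\Psi_t^\beta(x),\beta)=\phi_tV(x,\beta),\qquad\beta(\Psi^\beta_t(x))=\beta(x)-t.
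\]

\smallskip
\textit{Step 3: An explicit Jacobi field.}
Let $dA$ be the Busemann area form, and consider the measure $\varpi=\int\nu_x\,dA(x)$ on $SX$. Define smooth positive functions on $SX$ by
\[
 \rho=\frac{d\varpi}{d\ell},\qquad \kappa(v)=|dA(v,e(v))|,\qquad G=\frac\rho\kappa.
\]
All three are invariant under $v\mapsto-v$. We claim that
\begin{equation}\label{eq:claim}
 t\mapsto e^{-t}G(\phi_tv)\ \text{ solves \eqref{eq:jacobi} for every }v\in SX.
\end{equation}

Suppose that $V(\cdot,\beta)$ is differentiable at $x$, and put $v=V(x,\beta)$. The derivative of $\Psi_t^\beta$ at $x$ sends $v$ to $\phi_tv$ and sends $e(v)$ to a Jacobi field along $c_v$. Let $Y_{x,\beta}$ be the normal component of this field. It equals $1$ at $t=0$ and never vanishes, because $\Psi^\beta_t$ is locally bi-Lipschitz. So the Jacobian of $\Psi_t^\beta$ at $x$ with respect to $dA$ is
\[
 Y_{x,\beta}(t)\,\frac{\kappa(\phi_tv)}{\kappa(v)}.
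\]

Let $\psi\in C_c(SX)$. We use the invariance of $\ell$, then \eqref{eq:law}, and then the change of variables $y=\Psi^\beta_t(x)$. Writing $V=V(x,\beta)$ in the last line, we obtain
\begin{align*}
 \int\psi(v)\,\frac{\rho(\phi_tv)}{\rho(v)}\,d\varpi(v)
 &=\int\psi(\phi_{-t}v)\,d\varpi(v)\\
 &=\iint\psi\big(\phi_{-t}V(y,\beta)\big)\,e^{-\beta(y)}\,dA(y)\,d\lambda\\
 &=\iint\psi(V)\,e^t\,Y_{x,\beta}(t)\,\frac{\kappa(\phi_tV)}{\kappa(V)}\,e^{-\beta(x)}\,dA(x)\,d\lambda.
\end{align*}

Let $C_v$ and $S_v$ be the solutions of \eqref{eq:jacobi} with initial data $(1,0)$ and $(0,1)$. Then $Y_{x,\beta}=C_V+Y'_{x,\beta}(0)S_V$, and $Y'_{x,\beta}(0)$ is locally bounded by Step 2. By \eqref{eq:law}, the map $V$ pushes the measure $e^{-\beta(x)}\,dA\,d\lambda$ forward to $\varpi$. Let $b(v)$ be the conditional mean of $Y'_{x,\beta}(0)$ given $V=v$ for this measure. Since $\psi$ is arbitrary, for each $t$ we get
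\[
 e^{-t}\,\frac{G(\phi_tv)}{G(v)}=C_v(t)+b(v)S_v(t)\quad\text{for a.e. }v.
\]
For a.e.\ $v$ this holds for all rational $t$, and hence for all $t$. This proves \eqref{eq:claim} for a.e.\ $v$. Since $G$ is smooth, it holds for every $v$.

\smallskip
\textit{Step 4: Conclusion.}
Apply \eqref{eq:claim} to $-v$ and reverse time. Since $\phi_{-t}(-v)=-\phi_tv$, the function $e^tG(\phi_tv)$ also solves \eqref{eq:jacobi}. The Wronskian of the two solutions $e^{\pm t}G(\phi_tv)$ equals $2G(\phi_tv)^2$, and it is independent of $t$. Thus $G$ is constant along geodesics, and $e^t$ solves \eqref{eq:jacobi}. We conclude that $K=-1$.
\end{proof}

\section{An example}\label{sec:example}

We prove Theorem \ref{thm:HT} by smoothing the metric that counts crossings with a system of hyperbolic lines. The relation between Holmes--Thompson area and the number of crossings of such a system is taken from work of Cossarini \cite{Cos}.

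\begin{proof}[Proof of Theorem \ref{thm:HT}]
\textit{Step 1: A tiling.}
Let $W$ be the group generated by the reflections $s_1,\dots,s_5$ in the consecutive sides of a regular right-angled pentagon in the hyperbolic plane $(\D,g)$. Let $o$ be the center of the pentagon. The fixed lines of the reflections in $W$ are called \textit{walls}. The word length $|w|$ of $w\in W$ is the number of walls separating $o$ from $wo$. By the formula for the growth series of a right-angled Coxeter group \cite[Chap.\ 17]{Dav},
\[
 \sum_{w\in W}t^{|w|}=\Big(1-\frac{5t}{1+t}+\frac{5t^2}{(1+t)^2}\Big)^{-1}=\frac{(1+t)^2}{1-3t+t^2}.
\]
Hence $\sum_we^{-s|w|}<\infty$ whenever $s>h_0$, where
\[
 h_0=\log\frac{3+\sqrt5}{2}.
\]

Let $a,b,c$ be the non-zero elements of $(\Z/2)^2$. Consider the homomorphism $W\to(\Z/2)^2$ that sends $s_1,\dots,s_5$ to $a,b,a,b,c$. It is injective on the stabilizer of each vertex of the tiling, so its kernel $\Gamma$ acts freely. The surface $M_0=\D/\Gamma$ is tiled by $4$ pentagons, with $10$ edges and $5$ vertices. Thus $\chi(M_0)=-1$, and $M_0$ is the connected sum of a torus and a projective plane.

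The surface $M_0$ has non-orientable cyclic covers of every degree, and its orientable double cover has genus two. So every closed surface of negative Euler characteristic covers $M_0$. Passing to a finite cover preserves the entropy and multiplies the area and the Euler characteristic by the degree. It therefore suffices to treat $M_0$.

\smallskip
\textit{Step 2: The metrics.}
We color each wall by the image of its reflection in $\{a,b,c\}$. The coloring is $W$-invariant, and crossing walls have different colors. Fix $\varepsilon>0$ smaller than the distance from $o$ to the walls, and so small that two walls whose closed $\varepsilon$-neighborhoods meet must cross. Walls cross at right angles, and the hyperbolic plane contains no three pairwise perpendicular lines. Hence each point lies in at most two of these neighborhoods.

Choose a smooth non-decreasing function $\psi\colon\R\to[0,1]$ with $\psi(t)=1$ for $t\geq\varepsilon$ and $\psi(-t)=1-\psi(t)$. For a wall $L$, let $\varphi_L$ be the composition of $\psi$ with the signed distance to $L$. The quadratic form $(d\varphi_L)^2$ does not depend on the choice of sign. For $\eta\geq0$, define
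\[
 F_\eta=\sum_{j\in\{a,b,c\}}\Big(\eta^2g+\sum_{L\text{ of color }j}(d\varphi_L)^2\Big)^{1/2}.
\]
For $\eta>0$ this is a sum of three $W$-invariant Riemannian norms, so it defines a smooth reversible Finsler metric on $M_0$. Walls of the same color have disjoint neighborhoods, and therefore
\[
 F_\eta\geq F_0=\sum_L|d\varphi_L|.
\]

\smallskip
\textit{Step 3: Entropy and area.}
The $F_\eta$-distance from $o$ to $wo$ is at least $\sum_L|\varphi_L(wo)-\varphi_L(o)|=|w|$. Hence $h(M_0,F_\eta)\leq h_0$ for every $\eta>0$.

As $\eta\to0$, the dual unit balls of $F_\eta$ converge uniformly to those of $F_0$. At a point in the neighborhoods of two walls $L$ and $L'$, the dual ball of $F_0$ is the parallelogram with vertices $\pm d\varphi_L\pm d\varphi_{L'}$. Its area is $4|d\varphi_L\wedge d\varphi_{L'}|$. At all other points the dual ball has area zero. The signed distances to two perpendicular lines form a coordinate system on $\D$, so $\int|d\varphi_L\wedge d\varphi_{L'}|=1$. There are five crossings in $M_0$, and we obtain
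\[
 \lim_{\eta\to0}\AHT(M_0,F_\eta)=\frac{20}{\pi}.
\]
Finally, $(20/\pi)h_0^2=5.896\ldots<5.9$. Thus $F_\eta$ has the required property for all sufficiently small $\eta>0$.
\end{proof}

\end{document}
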